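\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newcommand{\R}{\mathbb{R}}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\e}{\epsilon}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cG}{\mathscr{G}}
\newcommand{\cE}{\mathscr{E}}
\newtheorem{stat}{Statement}[section]
\newtheorem{prop}[stat]{Proposition}
\newtheorem{cor}[stat]{Corollary}
\newtheorem{thm}[stat]{Theorem}
\newtheorem{lem}[stat]{Lemma}
\theoremstyle{definition}
\newtheorem{rema}[stat]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Hitting probabilities and polarity of points for systems of non-linear stochastic heat equations with degenerate noise}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study $\R^d$-valued solutions of non-linear stochastic heat equations in spatial dimension $1$, driven by space-time white noise, whose diffusion matrix has rank $r\le d$. In place of ellipticity, we assume that the noise fields and their first derivatives along one another span $\R^d$. We prove that points are polar if and only if $2d-r\ge6$. This includes the three critical cases $(d,r)=(4,2)$, $(5,4)$ and $(6,6)$. The range of the solution has Hausdorff dimension $\min(d,6,3+r/2)$, which need not be an integer. Hitting probabilities of compact sets are bounded below by a capacity and above by a Hausdorff measure, both relative to an anisotropic distance. The proofs rest on new lower bounds for the one-point density, an upper bound for the two-point density, and a multi-scale estimate that holds at every point of the sample path.
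\end{abstract}

\noindent{\it AMS subject classifications:} Primary: 60H15, 60J45; Secondary: 60H07, 60G60.

\noindent{\it Key words and phrases.} Hitting probabilities, critical dimension, stochastic heat equation, degenerate noise, Malliavin calculus.

\section{Introduction and main results}

Let $\dot W^1,\dots,\dot W^m$ be independent space-time white noises on $\R_+\times[0,1]$, and let $u$ be the $\R^d$-valued solution of
\begin{equation}\label{spde}
\frac{\partial u}{\partial t}=\frac{\partial^2u}{\partial x^2}+\sum_{j=1}^m\sigma_j(u)\,\dot W^j+b(u),
\end{equation}
with Neumann boundary conditions and a deterministic Lipschitz initial condition $u_0$. Here $\sigma_1,\dots,\sigma_m,b$ are vector fields on $\R^d$, and $\sigma$ is the matrix with columns $\sigma_j$. We ask which sets are visited by $u$. A set is \emph{polar} if $u((0,\infty)\times(0,1))$ a.s.\ does not meet it.

For the linear system with $\sigma=I_d$, \textsc{Mueller and Tribe} \cite{MT} showed that points are polar exactly when $d\ge6$. For uniformly elliptic $\sigma$, \textsc{Dalang, Khoshnevisan and Nualart} \cite{DKN07,DKN09} bounded hitting probabilities between $\mathrm{Cap}_{d-6+\eta}$ and $\cH_{d-6-\eta}$. They deduced that points are nonpolar for $d\le5$ and polar for $d\ge7$. \textsc{Dalang and Pu} \cite{DP} removed $\eta$ from the lower bound. \textsc{Dalang, Nualart and Pu} \cite{DNP} removed it from the upper bound when the components are independent. In critical dimensions, polarity of points is known for many Gaussian fields \cite{T,DMX17,HLX}, and \textsc{Dalang, Mueller and Xiao} \cite{DMX21} proved that almost all points are polar for the non-linear system with $d=6$.

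The hitting estimates just quoted require an invertible $\sigma$, so that there are as many noises as components. For ordinary stochastic differential equations, potential theory extends beyond ellipticity: see \textsc{Chaleyat-Maurel and Le Gall} \cite{CL} for diffusions and \textsc{Geng and Wang} \cite{GW} for fractional noise. Our objective is such a theory for \eqref{spde}, including a criterion for polarity that decides the critical cases.

Let $V_{ij}(a)=\sigma_j'(a)\sigma_i(a)$ be the derivative of $\sigma_j$ along $\sigma_i$, and set
\[
E_1(a)=\mathrm{span}\{\sigma_j(a)\},\qquad E_2(a)=E_1(a)+\mathrm{span}\{V_{ij}(a)\},
\]
\[
r_1(a)=\dim E_1(a),\qquad r_2(a)=\dim E_2(a),\qquad Q(a)=2r_2(a)-r_1(a).
\]
We use two hypotheses.
\begin{itemize}
\item[{\bf P1}] The fields $\sigma_j$ and $b$ are smooth, and are bounded together with all their derivatives.
\item[{\bf P2}] There is an $r$ such that $r_1(a)=r$ and $r_2(a)=d$ for all $a\in\R^d$.
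\end{itemize}
Under {\bf P2}, $Q=2d-r$. The elliptic case is $r=d$. Spanning conditions that use the $V_{ij}$ in place of Lie brackets were introduced by \textsc{Nualart and Sanz} \cite{NS} for hyperbolic equations. An example with $(d,r)=(4,2)$ is
\begin{equation}\label{example}
\sigma_1(a)=(1,0,\cos a_1,\sin a_1),\qquad \sigma_2(a)=(0,1,\sin a_1,-\cos a_1).
\end{equation}
An example with $d-1=r=m\ge2$ is $\sigma_j=e_j$ for $j<m$ and $\sigma_m(a)=e_m\cos a_1+e_{m+1}\sin a_1$.

For $z=(t,x)$ and $z'=(t',x')$, put $\Delta(z,z')=|t-t'|^{1/2}+|x-x'|$. Let $\pi(a)$ be the orthogonal projection onto $E_1(a)^\perp$, and define
\[
\dd(a,a')=|a'-a|+|\pi(a)(a'-a)|^{1/2},\qquad \ell(\rho)=\log(2+1/\rho).
\]
Throughout, $I\subset(0,\infty)$ and $J\subset(0,1)$ are compact intervals of positive length.

\begin{thm}\label{dens}
Assume {\bf P1} and {\bf P2}.
\begin{itemize}
\item[\rm(a)] For $z\in I\times J$, $u(z)$ has a smooth density $p_z$, and $(z,a)\mapsto p_z(a)$ is continuous.
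\item[\rm(b)] $p_z(a)>0$ for all $z\in I\times J$ and $a\in\R^d$.
\item[\rm(c)] Each point of $\R^d$ has a neighborhood $U$ with the following property. For every $q\ge1$ there is $C$ such that, for $z,z'\in I\times J$ with $\rho=\Delta(z,z')>0$, the vector $(u(z),u(z'))$ has a density on $U\times U$, and
\[
p_{z,z'}(a,a')\le C\,\ell(\rho)^C\rho^{-Q/2}\Big(1+\frac{\dd(a,a')^2}{\rho}\Big)^{-q}.
\]
\end{itemize}
\end{thm}

Over a parabolic box of size $\rho$, the solution moves by about $\rho^{1/2}$ along $E_1$, and by about $\rho$ in the transverse directions. This explains the exponent $Q/2$. For scalar equations, smoothness and positivity of densities are studied in \cite{BP,CHN}.

We turn to potential theory. Let $B(a,\delta)=\{a':\dd(a,a')<\delta\}$. For $\beta>0$ and $A$ compact, set
\[
\mathrm{Cap}^\dd_\beta(A)=\Big[\inf_\mu\iint\dd(a,a')^{-\beta}\mu(da)\mu(da')\Big]^{-1},\qquad
\cH^\dd_\beta(A)=\lim_{\e\downarrow0}\inf\sum_i\delta_i^\beta.
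\]
The first infimum is over probability measures on $A$. The second is over coverings of $A$ by sets $B(a_i,\delta_i)$ with $a_i\in A$ and $\delta_i\le\e$. For $\beta<0$ and $A\neq\emptyset$, the capacity is $1$ and the measure is infinite. Let $\TT$ be one of $I\times J$, $I\times\{x\}$ and $\{t\}\times J$, where $x\in J$ and $t\in I$, and let $\nu=6$, $4$ and $2$ respectively.

\begin{thm}\label{hit}
Assume {\bf P1} and {\bf P2}. For $\eta\in(0,1)$ and $L>0$, there is $c>0$ such that for all compact $A\subset[-L,L]^d$,
\[
c^{-1}\,\mathrm{Cap}^\dd_{Q-\nu+\eta}(A)\le\P\{u(\TT)\cap A\ne\emptyset\}\le c\,\cH^\dd_{Q-\nu-\eta}(A).
\]
\end{thm}

These bounds say nothing about points when $Q=6$. The next theorem, which is our main result, covers that case. Its first part involves only the first-order jet of $\sigma$ at one point.

\begin{thm}\label{polar}
Assume {\bf P1}.
\begin{itemize}
\item[\rm(a)] Every point $a$ with $Q(a)\ge6$ is polar.
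\item[\rm(b)] If {\bf P2} holds, then all points are polar when $2d-r\ge6$, and no point is polar when $2d-r\le5$.
\end{itemize}
\end{thm}

\begin{cor}\label{range}
Assume {\bf P1} and {\bf P2}. Then a.s., for the Euclidean metric,
\[
\dim_{\rm H}u(\TT)=\min\big(d,\ \nu,\ (\nu+r)/2\big).
\]
\end{cor}

Thus, under {\bf P2}, a system in $\R^4$ hits points with three independent noise directions but not with two, and a system in $\R^5$ needs all five. Adding an independent additive-noise coordinate to \eqref{example} gives a system in $\R^5$ whose range has dimension $9/2$.

\begin{rema}
(i) The case $(d,r)=(6,6)$ is the one left open in \cite[Corollary 1.4(a)]{DKN09}. The other two critical cases have an additional difficulty. The transverse components are not Lipschitz in $x$: their slope at scale $2^{-n}$ is a sum of $n$ terms of order one. A large slope makes returns to a point less likely. Our uniform bound on the slope is of order $n$, which is just enough because $\sum1/n=\infty$.

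(ii) For $m\ge2$, a generic first-order jet has $r_1=\min(d,m)$ and $r_2=\min(d,m+m^2)$. If $d>m+m^2$, then Theorem \ref{polar}(a) applies to such a jet. We do not settle the case of a single noise with $d\ge3$, which involves higher derivatives of $\sigma$. Nor do we remove $\eta$ from Theorem \ref{hit}; when $r=d$, the bounds of \cite{DP,DNP} are sharper where they apply.
\end{rema}

Section \ref{s2} derives the hitting results from Theorem \ref{dens} and two propositions. For Theorem \ref{polar}(a) we use the classical scheme of restarting at the first hit and showing that the Green function is infinite. The state at that time is a rough and atypical function. As in \textsc{Talagrand} \cite{T}, we look for favorable scales, but we need a positive proportion of them at every point. These are found in Section \ref{s7}.

Section \ref{s3} contains two results on Wiener functionals. The first obtains regularity of a law from the rank of a second derivative by van der Corput differencing; related ideas appear in \cite{BC,HMP}. The second proves positivity by a finite-dimensional change of variables, in the tradition of \cite{BL,BP}. Sections \ref{s4}--\ref{s6} prove the density estimates. To move the solution transversally to $E_1$, we use adapted controls that produce a spatial It\^o correction, an effect identified by \textsc{Hairer and Maas} \cite{HM}; compare also the support theorem of \cite{HS}.

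\section{Proof of Theorems \ref{hit}, \ref{polar} and Corollary \ref{range} (assuming the main estimates)}\label{s2}

We work on a bounded time interval $[0,T]$. Let $G_t(x,y)$ be the Neumann heat kernel and $g_t$ the heat kernel on $\R$. For $z=(t,x)$ and $w=(s,y)$, write $G(z,w)=G_{t-s}(x,y)1_{\{s<t\}}$. Functions on $[0,1]$ are extended to even $2$-periodic functions on $\R$. The solution with a continuous initial condition $\varphi$ is defined, following \textsc{Walsh} \cite{W}, by
\begin{equation}\label{mild}
u^\varphi(z)=(g_t*\varphi)(x)+\sum_j\int G(z,w)\sigma_j(u^\varphi(w))W^j(dw)+\int G(z,w)b(u^\varphi(w))\,dw .
\end{equation}
It is a strong Markov process in $C([0,1];\R^d)$, and $u=u^{u_0}$. For a random variable $Z$, the notation $Z=O(\lambda)$ means that $\|Z\|_p\le C_p\lambda$ for every $p<\infty$. Set
\[
X^j(z)=\int G(z,w)W^j(dw),\qquad R(z,z')=u(z')-u(z)-\sigma(u(z))(X(z')-X(z)).
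\]
By Lemma \ref{lin} in the Appendix, the increments of $u$ and $X$ at distance $\rho$ are $O(\rho^{1/2})$, and $R=O(\rho\ell(\rho))$. Hence the H\"older norms of $u$ and $X$ of order $2/5$, with respect to $\Delta$, have all moments. Chebyshev's inequality on a grid of mesh $\rho^{10}$ then gives the following. For all $\eta,k>0$, outside an event of probability at most $C\rho^k$,
\begin{equation}\label{modulus}
|X(z')-X(z)|\le\rho^{1/2-\eta},\quad |R(z,z')|\le\rho^{1-\eta}\qquad\text{whenever }\Delta(z,z')\le\rho .
\end{equation}

Under {\bf P2}, $\pi$ is smooth. Therefore, on bounded sets, $\dd$ is symmetric and satisfies the triangle inequality up to constant factors, and the volume $|B(a,\delta)|$ is of order $\delta^Q$.

\begin{proof}[Proof of Theorem \ref{hit}]
For the upper bound, cover $\TT$ by $C\delta^{-\nu}$ boxes of diameter at most $\rho=\delta^2$, and fix a point $z$ in each box. Suppose that \eqref{modulus} holds with a small exponent $\eta'$, and that $u(z')\in B(a,\delta)$ for some $z'$ in the box of $z$. Then $|u(z)-a|\le C\delta^{1-2\eta'}$. Since $\pi(a)\sigma(a)=0$, also $|\pi(a)(u(z)-a)|\le C\delta^{2-4\eta'}$. By Theorem \ref{dens}(a), this has probability at most $C\delta^{Q(1-2\eta')}$. So $u(\TT)$ meets $B(a,\delta)$ with probability at most $C\delta^{Q-\nu-\eta}$. Now sum over a covering of $A$.

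For the lower bound, let $\beta=Q-\nu+\eta$ and let $\mu$ be a probability measure on $A$. Finitely many closed balls, each inside a neighborhood $U$ from Theorem \ref{dens}(c), cover $[-L,L]^d$. Restricting $\mu$ to the heaviest one and normalizing increases its energy by at most a constant factor. So we assume that $\mu$ is carried by one such ball. The image of $dz\,dz'$ on $\TT^2$ under $\Delta$ has density at most $C\rho^{\nu/2-1}$. Hence
\[
\iint p_{z,z'}(a,a')\,dz\,dz'\le C\int_0^C\rho^{-1-\beta/2}\Big(1+\frac{\dd(a,a')^2}\rho\Big)^{-q}d\rho\le C\,\dd(a,a')^{-\beta^+}.
\]
Since $\beta^+<Q$, the average of $\dd^{-\beta^+}$ over $B(a,\delta)\times B(a',\delta)$ is at most $C\max(\delta,\dd(a,a'))^{-\beta^+}$. Therefore
\[
Z_\delta=\int_\TT dz\int\mu(da)\,\frac{1_{B(a,\delta)}(u(z))}{|B(a,\delta)|}
\]
satisfies $\E Z_\delta^2\le C\iint\dd^{-\beta^+}d\mu\,d\mu$. Also $\E Z_\delta\ge c$, by Theorem \ref{dens}(a) and (b). Use $\P\{Z_\delta>0\}\ge(\E Z_\delta)^2/\E Z_\delta^2$, let $\delta\to0$, and use the compactness of $A$ and $u(\TT)$.
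\end{proof}

\begin{proof}[Proof of Corollary \ref{range}]
By \eqref{modulus} and the Borel--Cantelli lemma, for all small dyadic $\rho$, the set $u(\TT)$ lies within distance $\rho^{1-\eta}$ of a union of $C\rho^{-\nu/2}$ flat $r$-dimensional discs of radius $C\rho^{1/2-\eta}$. Covering with balls of radius $C\rho^{1/2-\eta}$ gives the upper bound $\nu$. Covering with balls of radius $C\rho^{1-\eta}$ gives $(\nu+r)/2$.

Conversely, let $\beta=\beta_1+\beta_2$, where $0\le\beta_1<r$, and either $0\le\beta_2<d-r$ or $\beta_2=0$. Write $a'-a=\rho^{1/2}y_1+\rho y_2$ with $y_1\in E_1(a)$ and $y_2\perp E_1(a)$. Then $|a'-a|^{-\beta}\le(\rho^{1/2}|y_1|)^{-\beta_1}(\rho|y_2|)^{-\beta_2}$, and Theorem \ref{dens}(c) gives
\[
\E\big[|u(z)-u(z')|^{-\beta};\ u(z),u(z')\in U\big]\le C\ell(\rho)^C\rho^{-\beta_1/2-\beta_2}
\]
for bounded $U$. This is integrable over $\TT^2$ if $\beta_1+2\beta_2<\nu$. The supremum of the admissible $\beta$ is $\min(d,\nu,(\nu+r)/2)$. Countably many sets $U$ cover $\R^d$, so one of them has positive occupation measure. Frostman's energy criterion completes the proof.
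\end{proof}

Theorem \ref{polar}(a) needs two estimates that use only {\bf P1}. Fix $a$ with $r_1(a)\ge1$. Let $\Pi_1$ and $\Pi_2$ be matrices whose rows are orthonormal bases of $E_1(a)$ and of $E_2(a)\cap E_1(a)^\perp$, and let $\Pi=(\Pi_1,\Pi_2)$. When $r_2=r_1$, all terms with $\Pi_2$ are absent. Given a smooth function $0\le\chi\le1$ that equals $1$ near $a$, put
\[
q^\varphi_z(\delta)=\delta^{-r_2(a)}\,\E\big[\chi(u^\varphi(z));\ |\Pi(u^\varphi(z)-a)|<\delta\big],\qquad q_z^\varphi=\liminf_{\delta\to0}q_z^\varphi(\delta).
\]

\begin{prop}\label{local}
If the support of $\chi$ is small enough, then the following hold.
\begin{itemize}
\item[\rm(a)] $q_z^{u_0}(\delta)$ is bounded over $z\in I\times J$ and $\delta>0$.
\item[\rm(b)] For every $K$ there are $c,\rho_0>0$ with the following property. Let $\rho\le\rho_0$, $x\in J$ and $\vv\in\R^{r_2-r_1}$, and suppose that
\begin{gather}
|\varphi(x+\rho y)-a|\le K\rho^{2/5}(1+|y|)\quad\text{for all }y\in\R,\label{crude}\\
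\int_\R\Big(\frac{|\varphi(x+\rho y)-a|^2}{\rho}+\Big|\frac{\Pi_2(\varphi(x+\rho y)-a)}{\rho}-y\vv\Big|\Big)e^{-|y|}dy\le K.\label{good}
\end{gather}
Then $q^\varphi_{(\rho^2,\,x+\rho y_0)}\ge c\rho^{-Q(a)/2}$ whenever $|y_0|\le(1+|\vv|)^{-1}$.
\end{itemize}
\end{prop}

For a function $v$, a point $z=(t,x)$ and a scale $\rho$, write
\[
[v]_y=v(t,x+\rho y)-v(t,x),\qquad\langle v\rangle_y=[v]_y-y[v]_1 .
\]
Let $\mathfrak m$ be the sum of $e^{-|y|}dy$ and a unit mass at $y=2$, and set
\[
\Lambda(z,\rho)=\frac1\rho\int\Big(|[u]_y|^2+\big|\langle u\rangle_y-\sigma(u(z))\langle X\rangle_y\big|\Big)\,\mathfrak m(dy).
\]

\begin{prop}\label{paths}
There is $C$ such that a.s., for all large $n$,
\[
\sup_{z\in I\times J}\int_{4^{-n}}^{2^{-n}}\Lambda(z,\rho)\,\frac{d\rho}\rho\le Cn .
\]
\end{prop}

\begin{proof}[Proof of Theorem \ref{polar}]
Part (b) follows from part (a) and Theorem \ref{hit}. To prove (a), let $\tau$ be the first $t\in I$ such that $u(t,x)=a$ for some $x\in J$, with $\tau=\infty$ if there is none. It suffices to show that $\tau=\infty$ a.s. Let $I'\times J'$ be a compact rectangle in $(0,\infty)\times(0,1)$ whose interior contains $I\times J$. Proposition \ref{local}(a), the strong Markov property and Fatou's lemma give, for some $s_0>0$,
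\begin{equation}\label{green}
\E\Big[1_{\{\tau<\infty\}}\int_0^{s_0}\!\!\int_{J'}q^{u(\tau,\cdot)}_{(s,y)}\,dy\,ds\Big]\le\liminf_{\delta\to0}\int_{I'\times J'}q^{u_0}_z(\delta)\,dz<\infty .
\end{equation}
We show that the double integral is a.s.\ infinite on $\{\tau<\infty\}$.

Fix a path that is $2/5$-H\"older and satisfies Proposition \ref{paths}. Constants may now depend on the path. Choose $x\in J$ with $u(\tau,x)=a$, and put
\[
\varphi=u(\tau,\cdot),\qquad\Lambda(\rho)=\Lambda((\tau,x),\rho),\qquad\vv(\rho)=\rho^{-1}\Pi_2(\varphi(x+\rho)-a).
\]
Condition \eqref{crude} holds at all scales. Since $\Pi_2\sigma(a)=0$, the integral in \eqref{good}, with $\vv=\vv(\rho)$, is at most $\Lambda(\rho)$. The atom of $\mathfrak m$ gives $|\vv(2\rho)-\vv(\rho)|\le\Lambda(\rho)$.

Let $n$ be a power of $2$. Summing the bounds for $n,n/2,\dots$ yields $\int_{4^{-n}}^1\Lambda\,d\rho/\rho\le Cn$. By telescoping, the integral of $|\vv(\rho)|\,d\rho/\rho$ over each dyadic interval $[2^{-k-1},2^{-k}]\subset[4^{-n},1]$ is also at most $Cn$. Hence there is $K$, independent of $n$, such that
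\[
S_n=\{\rho\in[4^{-n},2^{-n}]:\ \Lambda(\rho)\le K,\ |\vv(\rho)|\le Kn\}
\]
has $d\rho/\rho$-measure at least $n/2$. For large $n$, Proposition \ref{local}(b) shows that the times $s=\rho^2$ with $\rho\in S_n$ contribute at least
\[
c\int_{S_n}\rho^{-Q(a)/2}\,\frac{\rho}{1+Kn}\,\rho\,d\rho\ \ge\ \frac c{1+Kn}\int_{S_n}\frac{d\rho}\rho\ \ge\ c'>0
\]
to the double integral in \eqref{green}. Here we used $Q(a)\ge6$. The sets $S_n$ are essentially disjoint, so the double integral is infinite.
\end{proof}

\section{Elements of Malliavin calculus}\label{s3}

We use the notation of \cite{N}. The Cameron--Martin space is $H=L^2([0,T]\times[0,1];\R^m)$, the derivative in the direction $h$ is $D_h$, and $\|\cdot\|_{k,p}$ are the Sobolev norms. Under {\bf P1}, $u^\varphi(z)\in\mathbb D^\infty$, with all Sobolev norms bounded in $z$ \cite[Proposition 4.3]{BP}, \cite[Proposition 4.1]{DKN09}.

Fix $n\in\{1,2\}$, $M\ge1$, and directions $h_\alpha\in H$ of norm at most $1$, indexed by $\alpha=(i,l)\in\{1,\dots,M\}\times\{1,\dots,n\}$. For a list $S$ of indices, $D_S$ is the corresponding iterated derivative. We write
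\[
|Z|_{k,p}=\max_{|S|=k}\|D_SZ\|_p .
\]
To a real $\Phi\in\mathbb D^\infty$ we associate an $M\times M$ matrix $\mathbf T$. If $n=1$, it is diagonal, with entries $D_{(i,1)}\Phi$. If $n=2$, its entries are $D_{(i,1)}D_{(i',2)}\Phi$.

\begin{prop}\label{vdc}
Let $\Phi,\Psi\in\mathbb D^\infty$, with $\Phi$ real. Suppose that $|\Psi|_{k,p}\le C_{k,p}$ for $k\ge0$ and $|\Phi|_{k,p}\le C_{k,p}$ for $k>n$. Let $\gamma\in(0,1)$, and let $\cG$ be the event that all singular values of $\mathbf T$ are at least $1/\gamma$. Then
\[
|\E[e^{i\Phi}\Psi]|\le\E[|\Psi|;\cG^c]+C\gamma^{M/2},
\]
where $C$ depends only on $M$ and on finitely many of the $C_{k,p}$.
\end{prop}

\begin{proof}
For $\theta\in\Theta=[-1,1]^{nM}$, let $Z^\theta$ be the translate of $Z$ by $h_\theta=\sum\theta_\alpha h_\alpha$, and let $\cE_\theta=\exp(-W(h_\theta)-\|h_\theta\|^2/2)$. The Cameron--Martin formula and Sobolev embedding on $\Theta$ give
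\[
\big\|\sup_\Theta|Z^\theta|\big\|_p\le C\max_{k\le nM}|Z|_{k,2p}
\]
for smooth cylindrical $Z$. By approximation, every $Z\in\mathbb D^\infty$ has a version of $Z^\theta$ that is smooth in $\theta$, obeys this bound, and satisfies $\partial_\alpha Z^\theta=(D_\alpha Z)^\theta$. If $\psi$ is a smooth probability density supported in $\Theta$, then
\[
\E[e^{i\Phi}\Psi]=\E\int e^{i\Phi^\theta}\Psi^\theta\cE_\theta\,\psi(\theta)\,d\theta .
\]
The event where the translate of $\cG$ fails for every $\theta\in\Theta$ contributes at most $\E[|\Psi|;\cG^c]$.

Otherwise, choose $\theta_*$ for which it holds, and let $P$ be the Taylor polynomial of $\Phi^\theta$ of degree $n$ at $\theta_*$. The integrand equals $e^{iP}A$, where $A=e^{i(\Phi^\theta-P)}\Psi^\theta\cE_\theta\psi$. The derivatives of $\Phi^\theta-P$ are controlled by those of $\Phi^\theta$ of order greater than $n$. So $\|A\|_{C^{M+1}}$ is dominated by a random variable that does not depend on $\theta_*$ and has mean at most $C$. It remains to show that
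\[
\Big|\int e^{iP}A\,d\theta\Big|\le C\gamma^{M/2}\|A\|_{C^{M+1}} .
\]
For $n=1$, integrate by parts, using $|\nabla P|\ge1/\gamma$. For $n=2$, split $\theta=(\theta',\theta'')$ according to $l$. The Cauchy--Schwarz inequality in $\theta''$ bounds the square of the left-hand side by
\[
C\int_{\R^M}\Big|\int e^{i(P(\theta'+y,\theta'')-P(\theta))}A(\theta'+y,\theta'')\overline{A(\theta)}\,d\theta\Big|\,dy .
\]
This phase is affine in $\theta$, and its gradient in $\theta''$ has norm at least $|y|/\gamma$. Integration by parts gives the bound $C\|A\|^2_{C^{M+1}}\int(1+|y|/\gamma)^{-M-1}dy=C'\gamma^M\|A\|^2_{C^{M+1}}$.
\end{proof}

In the next result, $W$ is an isonormal process on any separable Hilbert space, and $I_2(A)$ is the double integral of a symmetric Hilbert--Schmidt operator $A$.

\begin{prop}\label{chaos}
Let $F=(F_1,F_2)$, with $F_1=(W(f_i))_{i\le k}$ and $F_2=(W(l_j)+I_2(A_j))_{j\le k'}$. Suppose that the $f_i$ are linearly independent and that no nontrivial linear combination of the $A_j$ is of trace class. Then, for every $y=(y_1,y_2)$,
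\[
\liminf_{\delta\to0}\ \delta^{-k-k'}\,\P\{|F-y|<\delta\}>0 .
\]
\end{prop}

\begin{proof}
We may assume that the $f_i$ are orthonormal. Fix $\e>0$, and consider symmetric finite-rank operators $K$ with operator norm at most $\e$ that vanish on the $f_i$. Their images under $K\mapsto(\mathrm{tr}\,A_jK)_j$ form a symmetric convex set. By hypothesis, every nonzero linear form is unbounded on this set, so the set is $\R^{k'}$. We can therefore choose such operators $K_j$ with $\mathrm{tr}\,A_jK_{j'}=\delta_{jj'}$.

Let $\theta=(\theta_1,\theta_2)$ with $|\theta_1|,|\theta_2|\le L$, and let $\e$ be small in terms of $L$. Put $S=(\mathrm{Id}+\sum_j\theta_{2,j}K_j)^{1/2}$ and $h=\sum_i\theta_{1,i}f_i$. Let $F^\theta$ be obtained from $F$ by the substitution $W\mapsto SW+h$. This is an invertible affine change of finitely many Gaussian coordinates. Hence $\P\{F\in B\}=\E[1_B(F^\theta)\cE_\theta]$, where $\cE_\theta$ is positive and continuous in $\theta$. Since $\mathrm{tr}\,A_j(S^2-\mathrm{Id})=\theta_{2,j}$, we have
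\[
F_1^\theta=F_1+\theta_1,\qquad F_2^\theta=F_2^{(\theta_1,0)}+\theta_2+Z(\theta),
\]
where $Z_j(\theta)=W((S-\mathrm{Id})(l_j+2A_jh))+I_2(SA_jS-A_j)$. Both $Z$ and its gradient in $\theta$ are $O(\e)$. By Sobolev embedding, $\sup_\theta|Z|=O(\e)$.

Let $\theta_1^*=y_1-F_1$. Choose first $L$ and then $\e$ so that, with positive probability,
\[
|\theta_1^*|<L,\qquad|y_2-F_2^{(\theta_1^*,0)}|\le L-2,\qquad\sup_\theta|Z|\le1 .
\]
On this event, Brouwer's theorem gives $\theta_2^*$ with $|\theta_2^*|\le L-1$ and $F^{\theta^*}=y$. Since $F^\theta$ is smooth in $\theta$,
\[
\liminf_{\delta\to0}\ \delta^{-k-k'}\int1_{\{|F^\theta-y|<\delta\}}\,\cE_\theta\,d\theta>0
\]
on the same event. Take expectations and apply Fatou's lemma.
\end{proof}

\section{Existence, smoothness and boundedness of the one-point density}\label{s4}

The estimates of this section will be used three times, so we state them for the solution with any continuous initial condition, again denoted by $u$. Fix $z_0=(t,x)$, a scale $\rho>0$ that is bounded above, and a small $\gamma>0$. Put $\e=\rho\gamma^4$. We assume that $\mathbb B=[t-\e^2,t]\times[x-\e,x+\e]$ lies in $[0,T]\times[0,1]$, and that
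\begin{equation}\label{hyp}
u(z_0)=O(1),\qquad u(z)-u(z_0)=O(\e^{1/2})\quad\text{uniformly over }z\in\mathbb B .
\end{equation}
Let $V$ be either $\sigma_{j_1}$, in which case $n=1$, or $V_{j_1j_2}$, in which case $n=2$. For $i\le M$ and $l\le n$, let $\phi_{i,l}$ be $(\gamma\e)^{-2}$ times the indicator of
\[
\big[t-\e^2+(l-1)\gamma^2\e^2,\ t-\e^2+l\gamma^2\e^2\big]\times\big[x+\tfrac{i-1}M\e,\ x+\tfrac{i-1}M\e+\gamma\e\big].
\]
Write $\bar D_S$ for iterated derivatives in the directions $\phi_{i,l}e_{j_l}$, and set $v_S=\bar D_Su$ and $U_\alpha(z)=\int G(z,w)\phi_\alpha(w)\,dw$. Constants may depend on $M$, $p$ and the length of $S$, and $\gamma$ is small in terms of these.

\begin{lem}\label{freeze}
Let $S$ be nonempty and $z=(s,y)$ with $s\le t$.
\begin{itemize}
\item[\rm(a)] $v_S(z)=O(e^{-|y-x|/\e})$, and $v_S(z)=0$ if $s\le t-\e^2$.
\item[\rm(b)] $v_{(i,l)}(z)=U_{i,l}(z)\sigma_{j_l}(u(z_0))+O(\e^{1/2})$, with $U_{i,l}\le C$ and $U_{i,l}(z_0)\ge c\gamma$.
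\item[\rm(c)] If $n=2$, then $v_{(i,1),(i',2)}(z_0)=\kappa_{ii'}V(u(z_0))+O(\e^{1/2})$, where the $\kappa_{ii'}$ are nonrandom, $\kappa_{ii}\ge c\gamma$, and $0\le\kappa_{ii'}\le C\gamma^2$ for $i\ne i'$.
\end{itemize}
\end{lem}

\begin{proof}
Differentiating \eqref{mild} gives
\begin{multline}\label{veq}
v_S(z)=\sum_{\alpha=(i,l)\in S}\int G(z,w)\phi_\alpha(w)\,\bar D_{S\setminus\alpha}[\sigma_{j_l}(u(w))]\,dw\\
+\sum_j\int G(z,w)\,\bar D_S[\sigma_j(u(w))]\,W^j(dw)+\int G(z,w)\,\bar D_S[b(u(w))]\,dw .
\end{multline}
By adaptedness, everything vanishes before time $t-\e^2$. By \eqref{gauss}, for $k=1,2$ and $\tau\le\e^2$,
\[
\int G_\tau(y,y')^k\,e^{k|y-y'|/\e}\,dy'\le C\tau^{(1-k)/2}.
\]
In particular, $U_\alpha(z)\le Ce^{-|y-x|/\e}$. Let $N_S=\sup_{s\le t,\,y}e^{|y-x|/\e}\|v_S(s,y)\|_p$, which is finite. We argue by induction on $|S|$. The first sum in \eqref{veq} involves only shorter lists, so its weighted norm is at most $C$. In the other two terms, $v_S$ appears linearly with a bounded coefficient, together with products of lower derivatives. By Burkholder's inequality, their weighted norm is at most $C\e^{1/2}(1+N_S)$. Hence $N_S\le C$, which is (a), and these two terms are $O(\e^{1/2})$.

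The expansion in (b) now follows from \eqref{hyp}. In (c), the term $\alpha=(i,1)$ vanishes, because $v_{(i',2)}=0$ on the support of $\phi_{i,1}$. In the remaining term, insert (b) and \eqref{hyp}. This gives the expansion, with
\[
\kappa_{ii'}=\int G(z_0,w)\phi_{i',2}(w)U_{i,1}(w)\,dw .
\]
Since $G_\tau(y,y')\ge g_\tau(y-y')$, we have $U_{i,l}(z_0)\ge c\gamma$, and $U_{i,1}\ge c$ on the support of $\phi_{i,2}$. For $i'\ne i$, \eqref{gauss} gives $U_{i,1}\le Ce^{-c/\gamma^2}$ on the support of $\phi_{i',2}$.
\end{proof}

We apply Proposition \ref{vdc} with $h_{i,l}=\rho^{1/2}\gamma^3\phi_{i,l}e_{j_l}$. These directions have norm at most $C\gamma^{1/2}$. Therefore, for $k\ge1$,
\begin{gather}
|Z|_{k,p}\le C\gamma^{1/2}\|Z\|_{k,p},\qquad|u(z_0)|_{k,p}\le C(\rho^{1/2}\gamma^3)^k,\label{small}\\
|u(z)|_{k,p}\le C\exp(-\gamma^{-4}/2)\quad\text{if $z$ is not later than $z_0$ and $\Delta(z,z_0)\ge\rho$.}\label{far}
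\end{gather}
The last two bounds come from Lemma \ref{freeze}(a).

\begin{prop}\label{decay}
Let $L>0$, $\lambda=L\rho^{n/2}$ and $\gamma=\lambda^{-1/(3n+3)}$. Let $\Psi$ be a random variable and $\Xi$ a random vector, both in $\mathbb D^\infty$, with
\[
|\Xi|\le L,\qquad|\Xi\cdot V(u(z_0))|\ge c_0L\quad\text{on }\{\Psi\ne0\}.
\]
Suppose that, for each $M$, the quantities $|\Psi|_{k,p}$ $(k\ge0)$ and $|\Xi|_{k,p}$ $(k\ge1)$ are bounded by constants. Then for every $k$ and all large $\lambda$,
\[
|\E[e^{i\Xi\cdot u(z_0)}\Psi]|\le C_k\lambda^{-k}.
\]
\end{prop}

\begin{proof}
Let $\Phi=\Xi\cdot u(z_0)$, so that $D_S\Phi=\Xi\cdot D_Su(z_0)+O(1)$. For $|S|>n$, this is $O(1)$ by \eqref{small} and the choice of $\gamma$. For $|S|=n$, it equals $\gamma^{-3}L^{-1}\Xi\cdot v_S(z_0)+O(1)$. Since $\e^{1/2}\le C\gamma^2$, Lemma \ref{freeze} shows that $\mathbf T$ is a diagonal matrix plus $O(\gamma^{-1})$. On $\{\Psi\neq0\}$, the diagonal entries have modulus at least $c\gamma^{-2}$. Thus $\P(\{\Psi\ne0\}\cap\cG^c)\le C_p\gamma^p$ for every $p$. Apply Proposition \ref{vdc} with $M$ large.
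\end{proof}

Fix $a$. By compactness, there are $c_0>0$ and a ball $U_0$ around $a$ with the following property.
\begin{itemize}
\item[($*$)] For each unit vector $\xi\in E_2(a)$, there is a $V$ as above such that $|\xi'\cdot V(a')|\ge c_0$ whenever $a'\in U_0$ and $|\xi'-\xi|\le c_0$. If $\xi\in E_1(a)$, one can take $n=1$.
\end{itemize}
From now on, $\chi$ is supported in $U_0$.

\begin{proof}[Proof of Proposition \ref{local}(a) and Theorem \ref{dens}(a)]
For $z_0\in I\times J$ and initial condition $u_0$, \eqref{hyp} follows from Lemma \ref{lin}. Take $\rho=1$, $\Xi=\Pi^{\sf T}\xi$, $L=|\xi|$ and $\Psi=\chi(u(z_0))$. By ($*$) and Proposition \ref{decay}, $\E[e^{i\xi\cdot\Pi u(z_0)}\chi(u(z_0))]$ decays faster than every power of $|\xi|$, uniformly in $z_0$. It is also continuous in $z_0$. Fourier inversion gives both statements, since $\Pi$ is invertible under {\bf P2} and $a$ is arbitrary.
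\end{proof}

\section{Lower bounds on the one-point density}\label{s5}

\subsection{Small scales}

\begin{proof}[Proof of Proposition \ref{local}(b)]
Write $u=u^\varphi$, $\bar\varphi(s,\cdot)=g_s*\varphi$ and $z_0=(\rho^2,x+\rho y_0)$. Let
\[
Y=(Y_1,Y_2)=\big(\rho^{-1/2}\Pi_1(u(z_0)-a),\ \rho^{-1}\Pi_2(u(z_0)-a)\big),
\]
and let $\mu$ be the law of $Y$ weighted by $\chi(u(z_0))$. The rescaling has Jacobian $\rho^{-Q(a)/2}$. So it suffices to show that $\mu$ has a continuous density that is bounded below at $0$.
\medskip

\noindent\emph{Step 1: a uniform Fourier bound.} Since $\sigma$ and $b$ are bounded, $u-\bar\varphi$ vanishes at time $0$ and has increments $O(\Delta^{1/2})$, uniformly in $\varphi$. By \eqref{good}, on $\mathbb B$,
\[
|\bar\varphi-a|\le C\rho^{1/2},\qquad|\partial_y\bar\varphi|\le C\rho^{-1/2},\qquad|\partial_s\bar\varphi|\le C\rho^{-3/2}.
\]
Hence \eqref{hyp} holds and $u(z_0)-a=O(\rho^{1/2})$. We claim that $|\hat\mu(\xi_1,\xi_2)|\le C_k(1+|\xi|)^{-k}$ for every $k$.

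If $|\xi_2|\ge|\xi_1|^{1/2}$, apply Proposition \ref{decay} with $\Xi=\rho^{-1/2}\Pi_1^{\sf T}\xi_1+\rho^{-1}\Pi_2^{\sf T}\xi_2$ and $\Psi=\chi(u(z_0))$. Whichever $n$ is given by ($*$), we have $\lambda\ge|\Xi|\rho\ge|\xi_2|$.

Otherwise, take $\Xi=\rho^{-1/2}\Pi_1^{\sf T}\xi_1$, $n=1$ and $\Psi=\chi(u(z_0))e^{i\xi_2\cdot Y_2}$. Then $\lambda=|\xi_1|$ and $\gamma^3=|\xi_1|^{-1/2}$. It remains to check that $|Y_2|_{k,p}\le C\gamma^3$ for $k\ge1$. For $k\ge2$, this is \eqref{small}. For $k=1$, it follows from Lemma \ref{freeze}(b), because $\Pi_2\sigma(u(z_0))=O(\rho^{1/2})$.
\medskip

\noindent\emph{Step 2: the limit.} Suppose that the lower bound fails along a sequence of data with $\rho\to0$. For $z=(s,x+\rho y)$ with $s\le\rho^2$, condition \eqref{crude} gives $u(z)-a=O(\rho^{2/5}(1+|y|))$. Inserting this in \eqref{mild},
\[
u(z)=\bar\varphi(z)+\sigma(a)X(z)+O(\rho^{9/10}(1+|y|)).
\]
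By Taylor's formula,
\[
\sigma_j(u(z))=\sigma_j(a)+\sigma_j'(a)\big[\bar\varphi(z)-a+\sigma(a)X(z)\big]+O(\rho^{4/5}(1+|y|)^2).
\]
Insert this in \eqref{mild} again. The remainder and the drift contribute $O(\rho^{13/10})$ to $u(z_0)$, which is negligible in $Y$. The contribution of $\bar\varphi(z_0)-a$ to $Y$ is bounded, by \eqref{good} and because $|y_0\vv|\le1$.

Now rescale space-time parabolically by $\rho$ around $(0,x)$. Along a subsequence, $y_0$ converges, the bounded contribution converges to some $y_*$, and $\rho^{-1/2}(\varphi(x+\rho\,\cdot)-a)$ converges weakly in $L^2(e^{-|y|}dy)$. The heat flows of these functions converge pointwise and are dominated by $Cs^{-1/4}e^{|y|/2}$. The rescaled Neumann kernels converge to $g$, with the domination \eqref{gauss}. So the kernels of all the Wiener integrals converge in $L^2$. It follows that $\mu$ converges to the law of $y_*+F$, where, for white noises on $[0,1]\times\R$ and with $z_1=(1,\lim y_0)$,
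\begin{align*}
F_1&=\sum_j\Pi_1\sigma_j(a)\int g(z_1-w)\,W^j(dw),\\
F_2&=W(l)+\sum_{i,j}\Pi_2V_{ij}(a)\iint g(z_1-w)\,g(w-w')\,W^i(dw')\,W^j(dw).
\end{align*}
Here $g(s,y)=g_s(y)1_{\{s>0\}}$, and $l$ is a vector of deterministic kernels. By Step 1, the densities converge uniformly.
\medskip

\noindent\emph{Step 3: positivity.} We check the hypotheses of Proposition \ref{chaos}. The matrix $\Pi_1\sigma(a)$ has full row rank, so $F_1$ is nondegenerate. For $\xi\ne0$, choose $i,j$ with $\xi\cdot\Pi_2V_{ij}(a)\ne0$, and let $A$ be the operator of the second-chaos part of $\xi\cdot F_2$. In $[0,\frac12]\times[0,1]$, take $c\delta^{-3}$ disjoint pairs of boxes of size $\delta^2\times\delta$, the second box of each pair directly following the first in time. Let $f,f'$ be the $L^2$-normalized indicators of a pair. Then $|\langle A(fe_i),f'e_j\rangle|\ge c\delta^2$, because the transposed kernel vanishes by time ordering. The trace norm of $A$ is thus at least $c/\delta$ for every small $\delta$, so $A$ is not of trace class. By Proposition \ref{chaos}, the limit density is positive at $0$. This is a contradiction.
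\end{proof}

\subsection{Strict positivity}

\begin{lem}\label{support}
Assume {\bf P1} and {\bf P2}. For $t>0$, the support $\mathscr S$ of the law of $u(t,\cdot)$ in $C([0,1];\R^d)$ contains every constant function.
\end{lem}

\begin{proof}
Let $V\in C_c^\infty(\R^d;\R^d)$ and $\zeta\in C_c^\infty(0,1)$. We first show that the solution with drift $b(u)+\zeta(y)V(u)$ lies in $\mathscr S$ at time $t$, a.s.

By {\bf P2}, $V=\pi^{-1/2}\sum_{i,j}f_{ij}V_{ij}+\sum_jf_j\sigma_j$ with $f_{ij},f_j\in C_c^\infty$; in this proof, $\pi$ is the usual constant. Setting $H_i=\sum_jf_{ij}\sigma_j$, we can write
\[
V=\pi^{-1/2}\sum_iH_i'\sigma_i+H_0,
\]
where $H_0$ is also a combination of the $\sigma_j$ with coefficients in $C_c^\infty$. Put
\[
\nabla_\e F(s,y)=F(s,y+\e)-F(s,y),\qquad\xi^i=\e^{-1/2}\nabla_\e X^i,\qquad\psi^i=\mathrm{sgn}\,\xi^i .
\]
Let $u^\e$ solve \eqref{spde} with the additional drift
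\[
\zeta(y)H_0(u^\e)+\e^{-1/2}\zeta(y)\sum_iH_i(u^\e)\big(\psi^i(s,y-\e)-\psi^i(s,y)\big).
\]
This is a combination of the $\sigma_j(u^\e)$ with bounded adapted coefficients. By Girsanov's theorem and uniqueness in law, $u^\e(t,\cdot)\in\mathscr S$ a.s.

After summation by parts in $y$, the last sum contributes $\int G(z,w)B_\e(w)\,dw+\Gamma_\e(z)$ to the mild equation, where
\begin{align*}
B_\e&=\e^{-1/2}\zeta\sum_i\nabla_\e[H_i(u^\e)]\,\psi^i,\\
\Gamma_\e(z)&=\e^{-1/2}\sum_i\int\nabla_\e[G(z,\cdot)\zeta](w)\,H_i(u^\e(s,y+\e))\,\psi^i(w)\,dw .
\end{align*}
By \eqref{gauss}, the map $z\mapsto\partial_y[G(z,\cdot)\zeta]\in L^1$ is bounded and $1/2$-H\"older for $\Delta$. So $\Gamma_\e$ has $1/2$-H\"older norm at most $C\e^{1/2}$, including its supremum. Let $N=\sup\e^{-1/2}\|\nabla_\e u^\e\|_p$, which is finite. Then $\|B_\e\|_p\le CN$, and \eqref{slab} gives $N\le C+C\e^{1/2}N$. Thus $B_\e=O(1)$, and $u^\e$ has increments $O(\Delta^{1/2})$, uniformly in small $\e$. The proof of Lemma \ref{lin} with $k=0$ therefore applies to $u^\e$ and gives $\nabla_\e u^\e=\sigma(u^\e)\nabla_\e X+O(\e\ell(\e))$. Consequently,
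\[
B_\e=\zeta\sum_{i,k}(H_i'\sigma_k)(u^\e)\,\xi^k\,\mathrm{sgn}\,\xi^i+O(\e^{1/2}\ell(\e)).
\]

At interior points, the Gaussian vector $\xi(w)$ has covariance tending to $\frac12I_m$. Its values at two distinct times have covariance $O(\e^{1/2})$. Hence the fields $\xi^k\mathrm{sgn}\,\xi^i-\pi^{-1/2}\delta_{ik}$, which are $O(1)$, tend to $0$ in $L^2(\Omega)$ when integrated against any deterministic integrable function. We may freeze the bounded factor $(H_i'\sigma_k)(u^\e)$ on the cells of a fine partition, with an error that is small uniformly in $\e$. It follows that $u^\e$ satisfies the equation with drift $b+\zeta V$, up to a remainder that tends to $0$ in $L^2(\Omega)$. This convergence is uniform in $z$, by equicontinuity. Gronwall's lemma and the uniform H\"older bounds show that $u^\e(t,\cdot)$ converges in probability, in the supremum norm, to the solution of that equation. Since $\mathscr S$ is closed, the first claim follows.

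Letting $\zeta\uparrow1$ and then localizing in $u$, we see that the claim also holds for the drift $b(u)-\lambda(u-a)$, for any $\lambda>0$ and $a\in\R^d$. For this equation, $u-a$ has a mild form with kernel $e^{-\lambda\tau}G_\tau$. At time $t$ it is therefore $O(\lambda^{-1/4})$, with spatial increments $O(|x-x'|^{1/2})$ uniformly in $\lambda$. So the solution converges uniformly to $a$, in probability, as $\lambda\to\infty$. Thus $a\in\mathscr S$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dens}(b)]
Let $z=(t,x)$. Choose $\rho<\min(1,\sqrt t)$ so small that Proposition \ref{local}(b) applies with $K=4$. By Lemma \ref{support}, $\sup_y|u(t-\rho^2,y)-a|\le\rho$ with positive probability. On this event, $\varphi=u(t-\rho^2,\cdot)$ satisfies \eqref{crude} and \eqref{good} with $\vv=0$. The Markov property and Fatou's lemma give $p_z(a)>0$.
\end{proof}

\section{The upper bound on the two-point density}\label{s6}

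\begin{proof}[Proof of Theorem \ref{dens}(c)]
Fix $a_0\in\R^d$ and a ball $U_0$ satisfying ($*$) at $a_0$. Since the rank is constant, after shrinking $U_0$ we can choose smooth compactly supported matrix functions $\Pi_1(\cdot)$ and $\Pi_2(\cdot)$, with $r$ and $d-r$ rows, as follows. The matrix $\Pi=(\Pi_1,\Pi_2)$ has norm at most $1$, and $\Pi_2\sigma=0$ everywhere. On $U_0$, it is orthogonal and within $c_0$ of $\Pi(a_0)$. Let $\chi\in C_c^\infty(U_0)$ be nonnegative and equal to $1$ on a smaller ball $U$.

By the approximate symmetry of $\dd$, we may assume $t\le t'$. Write $\ell=\ell(\rho)$, and define
\[
Y_0=u(z),\quad Y_1=\frac{\Pi_1(u(z))(u(z')-u(z))}{\rho^{1/2}},\quad Y_2=\frac{\Pi_2(u(z))(u(z')-u(z))}{\rho}.
\]
Since $Y_2=\rho^{-1}\Pi_2(u(z))R(z,z')$, Lemma \ref{lin} gives $\|Y_i\|_{k,p}\le C\ell$. Hence
\[
\Psi_0=\ell^{-2q}\chi(u(z))\chi(u(z'))(1+|Y_1|^2+|Y_2|^2)^q
\]
has bounded Sobolev norms. Let $\kappa=1/36$. We claim that, for every $k$,
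\begin{equation}\label{two}
\big|\E\big[e^{i(\xi_0\cdot Y_0+\xi_1\cdot Y_1+\xi_2\cdot Y_2)}\Psi_0\big]\big|\le C_k|\xi|^{-k}\qquad\text{if }|\xi|\ge3(2+\ell)^{\kappa^{-3}}.
\end{equation}

Choose $l\in\{0,1,2\}$ maximizing $(1+|\xi_l|)^{\kappa^{-l}}$, and put $N=1+|\xi_l|$. Then
\[
|\xi|\le3N^{\kappa^{-2}},\qquad 2+\ell\le N^\kappa,\qquad|\xi_{l'}|\le N^\kappa\quad\text{for }l'>l .
\]
We shall apply Proposition \ref{decay} with $\lambda\ge cN$, so that $\gamma^{1/2}\le CN^{-2\kappa}$. By \eqref{small}, $|\xi_{l'}\cdot Y_{l'}|_{k,p}\le C$ for $l'>l$ and $k\ge1$. The factors $e^{i\xi_{l'}\cdot Y_{l'}}$ with $l'>l$ can therefore be included in $\Psi$, along with $\Psi_0$.

If $l=0$, take $z_0=z$, scale $1$ and $\Xi=\xi_0$.

If $l\ge1$, take $z_0=z'$ and scale $\rho$. For $l=1$, let
\[
\Xi=\rho^{-1/2}\Pi_1(u(z))^{\sf T}\xi_1,\qquad L=\rho^{-1/2}|\xi_1| .
\]
By ($*$) we can use $n=1$, so $\lambda=|\xi_1|$. For $l=2$, let
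\[
\Xi=\rho^{-1/2}\Pi_1(u(z))^{\sf T}\xi_1+\rho^{-1}\Pi_2(u(z))^{\sf T}\xi_2,\qquad L^2=\rho^{-1}|\xi_1|^2+\rho^{-2}|\xi_2|^2 .
\]
Then $\lambda\ge cL\rho\ge c|\xi_2|$ for either value of $n$. In both cases,
\[
\sum_{l'\le l}\xi_{l'}\cdot Y_{l'}=\Xi\cdot u(z')+(\xi_0-\Xi)\cdot u(z).
\]
The vector $\Xi$ and the last term depend only on $u(z)$. By \eqref{far}, their seminorms $|\cdot|_{k,p}$, for $k\ge1$, are at most $C\rho^{-1}N^{\kappa^{-2}}\exp(-cN^{4/9})$. This is bounded, because $\rho^{-1}\le\exp(N^\kappa)$. So $e^{i(\xi_0-\Xi)\cdot u(z)}$ can also be included in $\Psi$. Proposition \ref{decay} now gives \eqref{two}.

By Fourier inversion, the law of $(Y_0,Y_1,Y_2)$ weighted by $\Psi_0$ has a density bounded by $C\ell^C$. The corresponding change of variables $(a,a')\mapsto(a,y_1,y_2)$ is injective on $U_0\times\R^d$ and has Jacobian $\rho^{-r/2-(d-r)}=\rho^{-Q/2}$. Finally, $\dd(a,a')^2/\rho\le C(1+|y_1|^2+|y_2|^2)$. This proves the stated bound.
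\end{proof}

\section{The sample paths on many scales}\label{s7}

\begin{proof}[Proof of Proposition \ref{paths}]
Fix $z=(t,x)\in I\times J$, $y\in\R$ and a small $\rho$. In Steps 1 and 2, constants grow at most polynomially in $|y|$, so they are integrable for $\mathfrak m$. Let $f(w)=\langle G(\cdot,w)\rangle_y$, and write $w=(t-\tau,y')$. The operation $\langle\cdot\rangle_y$ annihilates affine functions of the space variable. So \eqref{gauss} and Taylor's formula give, for $0\le\kappa\le2$,
\begin{equation}\label{second}
\int_0^1f(w)^2\Delta(w,z)^\kappa\,dy'\le C\tau^{-1/2}(\rho+\sqrt\tau)^\kappa\min(1,\rho^4/\tau^2).
\end{equation}
In particular, $\int f^2\Delta(\cdot,z)^\kappa dw\le C\rho^{1+\kappa}$. In the same way, $\int|f|\,dw\le C\rho^2\ell(\rho)$. Define
\[
\XX^{ij}=\int f(w)X^i(w)\,W^j(dw)-X^i(z)\int f(w)\,W^j(dw).
\]

\noindent\emph{Step 1: reduction to the second chaos.} Let $\bar\rho=\rho^{3/5}$ and $\bar z=(t-\bar\rho^2,x)$. The initial condition and the drift contribute $O(\rho^2\ell(\rho))$ to $\langle u\rangle_y$. By \eqref{second}, in each of $\langle u\rangle_y$, $\langle X\rangle_y$ and $\XX^{ij}$, the stochastic integrals over $\{\tau>\bar\rho^2\}$ contribute $O(\rho^2\bar\rho^{-3/2})=O(\rho^{11/10})$. For $\tau\le\bar\rho^2$, Lemma \ref{lin} and Taylor's formula give
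\[
\sigma_j(u(w))=\sigma_j(u(\bar z))+\sum_iV_{ij}(u(\bar z))\big(X^i(w)-X^i(\bar z)\big)+O(\Delta(w,\bar z)^{0.99}).
\]
The remainder contributes $O(\rho^{1/2}\bar\rho^{0.99})$ to $\langle u\rangle_y$. The coefficients at $\bar z$ can be taken out of the stochastic integral. Using the same expansion at $w=z$, we obtain
\[
\langle u\rangle_y=\sigma(u(z))\langle X\rangle_y+\sum_{i,j}V_{ij}(u(\bar z))\,\XX^{ij}+O(\rho^{21/20}).
\]
Lemma \ref{lin} also compares $[u]_y$ with $\sigma(u(z))[X]_y$. Since $\sigma$ and the $V_{ij}$ are bounded,
\begin{equation}\label{model}
\Lambda(z,\rho)\le C\hat\Lambda(z,\rho)+O(\rho^{1/20}),\qquad\hat\Lambda=\frac1\rho\int\Big(|[X]_y|^2+\sum_{i,j}|\XX^{ij}|\Big)\mathfrak m(dy).
\end{equation}

\noindent\emph{Step 2: approximate independence of scales.} Let $Z$ be $\rho^{-1}|[X]_y|^2$ or $\rho^{-1}\XX^{ij}$. It is a constant plus a double Wiener integral. For $l\ge0$, let $\cG_l$ be generated by the noise in the window $4^{-l}\rho^2<\tau<4^l\rho^2$; thus $\cG_0$ is trivial. We claim that
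\begin{equation}\label{window}
|\E Z|\le C,\qquad\|Z-\E[Z\mid\cG_l]\|_2\le C2^{-l/2}.
\end{equation}
The kernel of $[X]_y$ has squared norm at most $C\rho$, of which at most $C2^{-l}\rho$ lies outside the window. This proves the claim in the first case.

In the second case, $|\E\XX^{ij}|\le\int|f|\,G(z,\cdot)\,dw\le C\rho$ by \eqref{second}, and the kernel of the double integral is
\[
f(w)\big(G(w,w')-G(z,w')\big).
\]
We bound its squared norm over three regions, using \eqref{slab} and \eqref{second}. Write $\Delta=\Delta(w,z)$, and let $t-\tau'$ be the time of $w'$.
\begin{itemize}
\item Over all $w'$, the integral of $(G(w,w')-G(z,w'))^2$ is at most $C\Delta$. The integral of $f^2\Delta$ over $w$ outside the window is at most $C2^{-l}\rho^2$.
\item Over $\tau'\le4^{-l}\rho^2$, the $w'$-integral is at most $C2^{-l}\rho$, while $\int f^2\le C\rho$.
\item Over $\tau'\ge4^l\rho^2$, the $w'$-integral is at most $C\Delta^2/(2^l\rho)$, while $\int f^2\Delta^2\le C\rho^3$.
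\end{itemize}
Each region contributes at most $C2^{-l}\rho^2$, which proves \eqref{window}.

Fix $\rho_*\in[\frac12,1]$, and let $Z_k$ be the variable $Z$ at scale $2^{-k}\rho_*$, for $n\le k<2n$. Write $Z_k=\E Z_k+\sum_{l\ge1}Z_{k,l}$, where $Z_{k,l}$ is the difference of the conditional expectations for the windows $l$ and $l-1$ at that scale. Each $Z_{k,l}$ lies in the second chaos and has $L^2$-norm at most $C2^{-l/2}$. By hypercontractivity,
\[
\E\exp(c\,2^{l/2}|Z_{k,l}|)\le2 .
\]
For $k$ in a fixed residue class modulo $2l$, the windows are disjoint, so the $Z_{k,l}$ are independent. The sum $\Sigma$ of their moduli satisfies $\E\exp(c2^{l/2}\Sigma)\le2^n$, and hence $\|\Sigma\|_n\le C2^{-l/2}n$. Sum over the $2l$ classes and over $l$. Then integrate in $\rho_*$ and $y$, using Minkowski's inequality. This gives a constant $C_1$, independent of $n$ and $z$, such that
\[
\Big\|\int_{4^{-n}}^{2^{-n}}\hat\Lambda(z,\rho)\,\frac{d\rho}\rho\Big\|_n\le C_1n .
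\]

\noindent\emph{Step 3: all points.} By Chebyshev's inequality, the last integral exceeds $2^{40}C_1n$ with probability at most $2^{-40n}$. The integral of the remainder in \eqref{model} is $O(2^{-n/20})$, so it exceeds $1$ with probability at most $C2^{-40n}$. A grid of $\Delta$-mesh $2^{-12n}$ in $I\times J$ has at most $C2^{36n}$ points. By the Borel--Cantelli lemma, the required bound holds at all grid points for all large $n$. Finally, H\"older continuity of $u$ and $X$ gives
\[
|\Lambda(z,\rho)-\Lambda(z',\rho)|\le C(\omega)\,\rho^{-1}\Delta(z,z')^{1/4}.
\]
This is at most $C(\omega)2^{-n}$ when $\rho\ge4^{-n}$ and $\Delta(z,z')\le2^{-12n}$, which extends the bound to all $z$.
\end{proof}

\section{Appendix}

The method of images gives, for $0<\tau\le T$ and $x,y\in[0,1]$,
\begin{equation}\label{gauss}
|\partial_\tau^i\partial_x^j\partial_y^kG_\tau(x,y)|\le C\tau^{-(1+2i+j+k)/2}\,e^{-c|x-y|^2/\tau}.
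\end{equation}
Let $t\le t'$, $\rho=\Delta(z,z')$ and $f=G(z',\cdot)-G(z,\cdot)$. Put $\rho_l=2^l\rho$ and $s_l=(t-\rho_l^2)^+$. Define the slabs $S_0=[s_0,t']\times[0,1]$ and $S_l=[s_l,s_{l-1}]\times[0,1]$ for $l\ge1$. At most $C\ell(\rho)$ of them have positive measure. On $S_0$, we bound the two terms of $f$ separately. On $S_l$ with $l\ge1$, the mean value theorem gives $|f|\le C\rho\rho_l^{-2}e^{-c|y-x|^2/\rho_l^2}$. It follows that
\begin{equation}\label{slab}
\int_{S_l}f^2\,(\rho_l+|y-x|)\,dw\le C\rho^2,\qquad\int f^2\,dw\le C\rho,\qquad\int|f|\,dw\le C\rho .
\end{equation}

The following is a Sobolev-norm version of the local linearization studied in \cite{FKM,HP}.

\begin{lem}\label{lin}
Assume {\bf P1}. For $k\ge0$, $p\ge2$ and $z,z'\in[0,T]\times[0,1]$, with $\rho=\Delta(z,z')$,
\[
\|u(z')-u(z)\|_{k,p}\le C\rho^{1/2},\qquad\|R(z,z')\|_{k,p}\le C\rho\,\ell(\rho).
\]
\end{lem}

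\begin{proof}
For adapted $Z$, the rule for differentiating a stochastic integral and Burkholder's inequality in Hilbert spaces give
\[
\Big\|\int Z(w)\,W^j(dw)\Big\|_{k,p}^2\le C\int\|Z(w)\|_{k,p}^2\,dw .
\]
Suppose that $t\le t'$. By \eqref{slab}, the Lipschitz initial condition and the drift contribute at most $C\rho$ to the increment of $u$, and the stochastic integral contributes at most $C\rho^{1/2}$. This proves the first bound. By the chain rule, the same bound holds for the increments of $\sigma_j(u)$.

Let $z_l=(s_l,x)$. The contribution of $W^j$ on $S_l$ to $R(z,z')$ is
\[
\int_{S_l}f(w)\big(\sigma_j(u(w))-\sigma_j(u(z_l))\big)W^j(dw)+\big(\sigma_j(u(z_l))-\sigma_j(u(z))\big)\int_{S_l}f\,dW^j .
\]
The first integrand is adapted, and $\Delta(w,z_l)\le C\rho_l+|y-x|$. Also $\Delta(z,z_l)\le\rho_l$. By \eqref{slab} and H\"older's inequality, both terms have norm at most $C\rho$. Summing over the slabs gives the second bound. The case $t>t'$ follows from
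\[
R(z,z')+R(z',z)=\big(\sigma(u(z'))-\sigma(u(z))\big)\big(X(z')-X(z)\big).\qedhere
\]
\end{proof}

\end{document}
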